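# Sharp growth rates for the number of atoms of the Gaussian NPMLE

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the size of the model selected by the nonparametric maximum likelihood estimator (NPMLE) of a Gaussian location mixture, for every compactly supported mixing distribution. With probability tending to one, the estimator has $(1+o(1))k_n+\Theta(\sqrt{\log n})$ atoms, where $k_n$ is the least number of components that approximate the true density within Hellinger distance $n^{-1/2}$. For finite mixtures the order is $\sqrt{\log n}$, which answers a question of Polyanskiy and Wu. For mixing distributions with a density, the number of atoms is asymptotic to $\log n/(2\log\log n)$.

## 1 Introduction

A Gaussian location mixture is a density $f_Q=\phi*Q$, where $\phi$ is the standard normal density and $Q$ is a probability measure on $\mathbb R$. Let $X_1,\dots,X_n$ be independent with density $f=f_G$, where $G$ is supported on $[-A,A]$. The NPMLE [7] is the probability measure $\hat G$ on $\mathbb R$ that maximises $\sum_j\log f_Q(X_j)$ over all $Q$. We compare the *fitted order*
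$$K_n=|\operatorname{supp}\hat G|$$
with the *approximation order*
$$k_n=\min\bigl\{|\operatorname{supp}Q| : \operatorname{supp}Q\subset[-A,A],\ H(f_Q,f)\le n^{-1/2}\bigr\},$$
where $H^2(f,g)=\int(\sqrt f-\sqrt g)^2$.

It is classical that $\hat G$ exists, is unique, and has at most $n$ atoms, all lying between the smallest and the largest observation [10, 11]. Polyanskiy and Wu [13] proved that $K_n=O(\log n)$ with high probability for every sub-Gaussian $G$. They asked whether this is tight when the data come from a finite mixture, such as a single Gaussian. The following theorem gives the order of $K_n$ for every compactly supported $G$.

**Theorem 1.1.** *For every $A\ge1$ there are constants $c,C>0$ such that, for every $\varepsilon\in(0,1)$,*
$$(1-\varepsilon)k_n+c\sqrt{\log n}\ \le\ K_n\ \le\ (1+\varepsilon)k_n+C\sqrt{\log n}$$
*with probability tending to one as $n\to\infty$, uniformly over all $G$ supported on $[-A,A]$.*

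Either term can dominate.

**Example 1.2.** Let $G$ have finite support, for instance $G=\delta_0$. Then $k_n$ is bounded, so $K_n$ is of exact order $\sqrt{\log n}$. The NPMLE thus overestimates the number of components by a diverging amount, but the bound $O(\log n)$ is not tight.

**Example 1.3.** Let $G$ have a nonzero absolutely continuous part. Then $k_n\sim\log n/(2\log\log n)$ by Lemma A.4, so
$$K_n\cdot\frac{2\log\log n}{\log n}\to1\quad\text{in probability}.$$
To first order, the NPMLE uses no more atoms than an oracle that knows $G$.

The upper bound improves the $O(\log n)$ bound of [13], which is to our knowledge the best available, for every compactly supported $G$. The quantity $k_n$ is a version, for a single $G$, of the statistical degree in [13].

For the lower bound, a comparison with $k_n$ is natural in view of known Hellinger rates [14, 16] and results on approximation by finite mixtures [12]. We know of no earlier diverging lower bound for finite mixtures. The closest result is that of Jiang and Zhang [5], who showed that the nonparametric likelihood ratio statistic diverges at least at rate $\sqrt{\log n}$ under a Gaussian null. We do not determine the best constants in front of $\sqrt{\log n}$.

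The proof follows the scheme used by Leskelä and Zhukov [9] to find sharp sub-Gaussian constants, whose roots are in the theory of Chebyshev systems [6]. When one optimises over probability measures, the Lagrange multiplier rule makes every atom of the optimiser a double zero of an explicit function, and a count of zeros bounds the support. In [9] that function has four terms and Rolle's theorem suffices. Here it has $n$ random terms, and we count with Jensen's formula, as was done in [13] and, for channel capacity, in [3]. The new step is to bound the function from below, at its natural size, at many real points. This allows us to count locally.

Two further tools are borrowed. The Gaussian process in Section 2.3 goes back to the work of Hartigan [4] and Bickel and Chernoff [1] on two-component mixtures. The use of Hermite polynomials, squared node polynomials and Gauss quadrature follows Wu and Yang [15].

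Section 2 proves the upper bound and contains most of the work. Section 3 derives the lower bound from the same lemmas. Appendix A collects auxiliary results.

## 2 Proof of upper bound

Write $\hat f=f_{\hat G}$. The Lagrange condition for $\hat G$ [10] states that
$$D(\theta)=\frac1n\sum_{j=1}^n\frac{\phi(X_j-\theta)}{\hat f(X_j)}-1$$
is nonpositive on $\mathbb R$ and vanishes on $\operatorname{supp}\hat G$. Every atom is therefore a zero of multiplicity at least two of the entire function $D$. We proceed as follows.

1. We bound $D$ in the complex plane (Section 2.1).
2. We determine the number and the effect of the atoms near the origin (Section 2.2).
3. Further out, we write $D$ as a Gaussian process minus a nonnegative term (Section 2.3).
4. We count zeros, starting from points where this process is negative (Section 2.4).

Throughout, $n$ is large, and the positive constants $c,C$ depend only on $A$ and may change from line to line. All limits are uniform in $G$, and "whp" means with probability tending to one. We write $N(E)$ for the number of atoms of $\hat G$ in $E$, and $\theta=s+\mathrm iy$ for complex arguments. Put
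$$L=\sqrt{\log n},\quad k=k_n+\lceil L\rceil,\quad m=2k,\quad R=\sqrt m,\quad r=R^{2/3},\quad \bar r=R^{7/8}.$$
By Lemma A.1, $\sqrt L\le R=o(L)$. In particular, powers of $L$ are absorbed by $e^{R}$.

### 2.1 Bounds on the multiplier function

The derivative $(\log f_Q)'(x)+x$ is the posterior mean of the location under the prior $Q$, and $(\log f_Q)''(x)+1$ is the posterior variance. Hence
$$\Bigl|\log\frac{f(x+w)}{f(x)}+xw+\frac{w^2}2\Bigr|\le A|w|,\qquad \frac{\phi(x)}{f(x)}\le Ce^{A|x|}.\tag{2.1}$$
For real $s$ define
$$v(s)=\frac{\phi(s)}{\sqrt{f(2s)}},\qquad g_s(x)=\frac{\phi(x-s)}{v(s)\sqrt{f(x)}}.$$
Then (2.1) gives
$$\bigl|\log g_s(x)+\tfrac14(x-2s)^2\bigr|\le A|x-2s|,\qquad g_s(x)+|g_s'(x)|\le Ce^{-(x-2s)^2/8},\tag{2.2}$$
and
$$|(\log v)'(s)-s|\le A,\qquad v(s)=e^{s^2/2+O(1+|s|)}.\tag{2.3}$$
We also use the identity $\phi(x-\theta)=e^{y^2/2}e^{\mathrm iy(x-s)}\phi(x-s)$.

Let $\beta_-<0<\beta_+$ solve $f(\beta_\pm)=1/n$, so that $|\beta_\pm|=\sqrt2L+O(1)$. Let $b_-$ and $b_+$ be the smallest and the largest observation, and put
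$$J=[b_-,b_+],\qquad I=[\beta_-+1,\beta_+-1].$$
Let $F$ and $F_n$ be the true and the empirical distribution function. We use two published results.

* One has $\mathbb E H^2(\hat f,f)\le C(\log n)^2/n$ [14, Corollary 2.2]; see also [16].
* On a suitable probability space there is a Brownian bridge $B_0$ with $\sup_x|\sqrt n(F_n-F)(x)-B_0(F(x))|=O_P(\log n/\sqrt n)$ [8].

Put $B=B_0\circ F$. After adjoining an independent standard normal variable $\zeta$, we can write $dB=\sqrt f\,dW-\zeta f\,dx$, where $W$ is a two-sided Brownian motion. Let $\Omega$ be the event that

(a) $H(\hat f,f)\le L^3/\sqrt n$;

(b) $|b_\pm-\beta_\pm|\le(\log L)/L$;

(c) $\sup|\sqrt n(F_n-F)-B|\le L^3/\sqrt n$, $\ |\zeta|\le L$, and $|B|\le CL\sqrt f$ on $J$.

This event holds whp. For (b), use (2.1) and the fact that the tail mass beyond a point $x$ with $|x|\ge A+1$ is of order $f(x)/|x|$. For the last part of (c), note that $F(1-F)\le Cf$. By the law of the iterated logarithm, whp $|B_0(t)|\le L\sqrt{t(1-t)}$ for all $t\in[n^{-2},1-n^{-2}]$.

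On $\Omega$ we have $I\subset J\subset[-2L,2L]$ and $L^{-C}\le nf(b_\pm)\le L^C$. Moreover, $nf\ge L^{-C}$ on $J$, and $nf\ge e^{cL}$ within distance $1/2$ of $I$. The lemmas of this section are deterministic statements on $\Omega$.

**Lemma 2.1.** *The function $u=\log(\hat f/f)$ satisfies $|u'|\le3L$ on $\mathbb R$, $|u|\le C\log L$ on $J\cup[\beta_-,\beta_+]$, and $|u|+|u'|\le e^{-cL}$ on $I$.*

*Proof.* Since $\hat G$ is supported on $[-2L,2L]$, we have $|u'|\le3L$ and $|u''|\le4L^2$. Fix $|x|\le2L$ and put $\delta=\min(|u(x)|,1)$. Within distance $\delta/(6L)$ of $x$ we have $|u|\ge\delta/2$ and $f\ge cf(x)$. Because $H^2(\hat f,f)=\int f(e^{u/2}-1)^2$, condition (a) yields
$$\delta^3\le \frac{CL^7}{nf(x)}.$$
Thus $|u|\le1$ on $[\beta_-+C(\log L)/L,\ \beta_+-C(\log L)/L]$, and the bound on $u'$ gives the second claim. Likewise $|u|\le e^{-cL}$ within distance $1/2$ of $I$. Interpolating between this and the bound on $u''$ gives the last claim. ∎

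Define the signed measure $d\sigma=\hat f^{-1}dF_n-dx$, so that $D(\theta)=\int\phi(x-\theta)\,d\sigma(x)$. For a complex-valued $C^1$ function $\psi$ and a set $E$, put
$$[\psi]_E=\sup_E\frac{|\psi|+|\psi'|}{\sqrt f}.$$

**Lemma 2.2.** *For every interval $E\subset\mathbb R$,*
$$\sqrt n\,\Bigl|\int_E\psi\,d\sigma\Bigr|\le L^C[\psi]_E.\tag{2.4}$$
*Furthermore,*
$$\sqrt n\int_I\psi\,d\sigma=\int_I\frac{\psi}{\sqrt f}\,dW-\zeta\int_I\psi\,dx-\sqrt n\int_I\psi\,\frac{\hat f-f}{f}\,dx+O\bigl(e^{-cL}[\psi]_I\bigr).\tag{2.5}$$

*Proof.* Outside $J$ we have $d\sigma=-dx$, and $\int_{J^c}\sqrt f\le L^C/\sqrt n$. On $J$ write
$$d\sigma=\frac{d(F_n-F)}{\hat f}+\frac{f-\hat f}{\hat f}\,dx .$$
By (c), $|F_n-F|\le L^C\sqrt{f/n}$ on $J$, and the same holds for left limits. By Lemma 2.1, both $\psi/\hat f$ and its derivative are at most $L^C[\psi]_E/\sqrt f$ in modulus on $E\cap J$. Integration by parts therefore bounds the first part of $\sigma$. For the second part, use
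$$\frac{|f-\hat f|}{\hat f}\le L^C\,\frac{|\sqrt f-\sqrt{\hat f}|}{\sqrt f},$$
the Cauchy–Schwarz inequality, and (a). This proves (2.4).

On $I$, replace the factor $1/\hat f=e^{-u}/f$ by $1/f$ in both parts. The same estimates and Lemma 2.1 bound the error by $L^Ce^{-cL}[\psi]_I$. Next replace $\sqrt n(F_n-F)$ by $B$. Integration by parts and (c) bound this error by $L^C[\psi]_I/\sqrt{n\min_If}$. This proves (2.5). ∎

Taking $\psi=\phi(\cdot-\theta)$ in (2.4), we obtain
$$\sqrt n\,|D(\theta)|\le L^C(1+|\theta|)\,e^{y^2/2}\,v(s),\qquad\theta\in\mathbb C.\tag{2.6}$$

### 2.2 Atoms near the origin

Choose a measure $Q$ that attains the minimum defining $k_n$. Let $\alpha_1,\dots,\alpha_m\in[-A,A]$ list each atom of $Q$ twice, followed by zeros, and put
$$p_j(a)=\prod_{l\le j}(a-\alpha_l),\qquad 0\le j\le m.$$
Then $p_m\ge0$ and $\int p_m\,dQ=0$. Applying Lemma A.2 to $Q$ and then to $\hat G$ gives
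$$\int p_m\,dG\le e^{CR}\sqrt{m!/n},\qquad\int p_m\,d\hat G\le e^{CR}\sqrt{m!/n}.\tag{2.7}$$
Let $\hat G_0$ and $\hat G_1$ be the restrictions of $\hat G$ to $[-R,R]$ and to its complement.

**Lemma 2.3.** *We have $\hat G_1(\mathbb R)\le e^{CR-R^2/2}/\sqrt n$, and for all real $x$,*
$$|f_{\hat G_0}(x)-f(x)|\le e^{CR}\sqrt{f(x)/n}\;e^{-(|x|-2R)_+^2/8}.$$

*Proof.* For $|a|>R$ we have $|p_j(a)|\le(R-A)^{j-m}p_m(a)\le e^{CR}R^{j-m}p_m(a)$. Hence (2.7) gives
$$\int|p_j|\,d\hat G_1\le e^{CR}R^{j-m}\sqrt{m!/n}\le e^{CR}\sqrt{j!/n}.$$
The first inequality with $j=0$, and Stirling's formula, give the first claim. Together with Lemma A.2, the display shows that $\Delta=\hat G_0-G$ satisfies
$$\Bigl|\int p_j\,d\Delta\Bigr|\le e^{CR}\sqrt{j!/n},\qquad \int p_m\,d|\Delta|\le e^{CR}\sqrt{m!/n}.\tag{2.8}$$

Newton's interpolation formula reads
$$\phi(x-a)=\sum_{j<m}c_jp_j(a)+c_m(a)p_m(a),$$
where
$$c_j=\frac1{2\pi\mathrm i}\oint\frac{\phi(x-z)}{p_{j+1}(z)}\,dz,\qquad c_m(a)=\frac1{2\pi\mathrm i}\oint\frac{\phi(x-z)}{p_m(z)(z-a)}\,dz.$$
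For the coefficient with index $j\le m$, integrate over the circle $|z|=\rho_j=\sqrt j+A+1$. On this circle $|z-\alpha_l|\ge\sqrt j+1$. For $j=m$ and $|a|\le R$, also $|z-a|\ge1$. By (A.1) and Stirling's formula, for all $j\le m$ and $|a|\le R$,
$$\sqrt{j!}\,|c_j|\le e^{CR}\sqrt{\phi(x)}\,e^{-(|x|-2\rho_m)_+^2/4}.$$
Integrate Newton's formula against $\Delta$ and use (2.8). Finally, replace $\sqrt\phi$ by $\sqrt f$ using (2.1). Both this replacement and the difference $\rho_m-R=A+1$ are absorbed by enlarging $C$ and changing $1/4$ to $1/8$. ∎

**Lemma 2.4.** *For fixed $\delta,\varepsilon\in(0,1)$ and all large $n$,*
$$N([-\delta R,\delta R])\ge k_n-\varepsilon k.$$

*Proof.* Let $\theta_1,\dots,\theta_K$ be the atoms in this interval, and suppose that $K<k_n-\varepsilon k$. In this proof, $C$ may also depend on $\delta$ and $\varepsilon$. Define
$$q(a)=\prod_{l=1}^K\Bigl(\frac{a-\theta_l}{\max(1,|\theta_l|)}\Bigr)^2 .$$
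The absolute values of its coefficients sum to at most $4^K$. Lemma A.2 therefore gives
$$\Bigl|\int q\,d(\hat G-G)\Bigr|\le C^kR^{2K}/\sqrt n.$$
The polynomial $q$ vanishes at all atoms in $[-\delta R,\delta R]$. Outside this interval,
$$q(a)\le(2|a|)^{2K}\le C^k(\delta R)^{2K-m}p_m(a).$$
By (2.7) and $\sqrt{m!}\le R^m$, it follows that $\int q\,d\hat G\le C^kR^{2K}/\sqrt n$. Hence $\int q\,dG$ obeys a bound of the same form.

Let $\theta_l'$ be the point of $[-A,A]$ nearest to $\theta_l$. For $|a|\le A$,
$$\frac{|a-\theta_l|}{\max(1,|\theta_l|)}\ge c|a-\theta_l'|.$$
With $\gamma_j$ as defined in Appendix A, we conclude that $\gamma_K\le C^kR^{2K}/\sqrt n$.

Take $j=k_n-1$. Then $j-K\ge\varepsilon k/2$, and in particular $j\ge\varepsilon R^2/4$. Also $\gamma_j\le A^{2(j-K)}\gamma_K$. Lemma A.1 now provides a measure $G_j$ on $[-A,A]$ with at most $j$ atoms such that
$$H(f_{G_j},f)\le C^kR^{2K-2j}/\sqrt n\le(CR^{-\varepsilon})^k/\sqrt n<1/\sqrt n .$$
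This contradicts the definition of $k_n$. ∎

### 2.3 Reduction to a Gaussian process

We now work on the positive half-line. Write $\beta=\beta_+$ and $b=b_+$, and put
$$S=[R+r,\ \beta/2-r],\qquad \bar S=[R+\bar r,\ \beta/2-\bar r].$$
Both intervals are deterministic and have length of order $L$. Define
$$Z(\theta)=\int_I\frac{\phi(x-\theta)}{\sqrt{f(x)}}\,dW(x),\qquad \Xi(\theta)=\sqrt n\int_I\phi(x-\theta)\frac{f_{\hat G_1}(x)}{f(x)}\,dx.$$
Then
$$\Xi(s)\ge0,\qquad|\Xi(\theta)|\le e^{y^2/2}\,\Xi(s).\tag{2.9}$$

The process $\xi_s=Z(s)/v(s)$ is centered Gaussian, with covariance $\Gamma(s,a)=\int_Ig_sg_a$. By (2.2),
$$0\le\Gamma(s,a)\le Ce^{-|s-a|},\qquad \Gamma(s,a)\ge c\quad\text{if } s\in S,\ |s-a|\le1.\tag{2.10}$$
For integers $j$, and integers $0\le l\le L$, put
$$\omega_j=\sup_{j\le x\le j+1}|W(x)-W(j)|,\qquad Y_l=1+\sum_{|j|\le2L}\omega_je^{-|j-2l|}.$$
Integrating by parts on each unit interval and using (2.2), we get
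$$|Z(\theta)|\le Ce^{y^2}v(s)Y_{\lfloor s\rfloor},\qquad s\in S.\tag{2.11}$$

**Lemma 2.5.** *Uniformly for $s\in S$ and $y\in\mathbb R$,*
$$\sqrt n\,D(\theta)=Z(\theta)-\Xi(\theta)+o(1)\,e^{y^2}v(s).$$

*Proof.* Put $\psi=\phi(\cdot-\theta)$. Apply (2.5) on $I$, and apply (2.4) on the two components of $I^c$. Apart from $Z$ and $-\Xi$, four terms arise. We divide each by $e^{y^2}v(s)$.

The remainder in (2.5) contributes at most $CLe^{-cL}$. The integral over $I^c$ contributes at most $L^Ce^{-cr^2}$, because $2s$ is at distance at least $r$ from $I^c$. The term containing $\zeta$ contributes at most $L/v(s)\le Le^{-cR^2}$. By Lemma 2.3, the term containing $f_{\hat G_0}-f$ contributes at most
$$e^{CR}\int g_s(x)e^{-(|x|-2R)_+^2/8}\,dx\le e^{CR-cr^2}.$$
All four bounds tend to zero, since $r^2=R^{4/3}$ and $R\ge\sqrt L$. ∎

Let $\mathcal O$ be the set of integers $l$ for which $[l,l+1)\cap S$ contains an atom of $\hat G$.

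**Lemma 2.6.** *Uniformly for $s\in\bar S$,*
$$\frac{\Xi(s)}{v(s)}\le C\sum_{l\in\mathcal O}Y_l\,e^{-|s-l|}+o(1).$$

*Proof.* Put $\nu(da)=\sqrt n\,v(a)\hat G_1(da)$, so that
$$\frac{\Xi(s)}{v(s)}=\int\Gamma(s,a)\,\nu(da).$$
We split this integral according to the position of $a$.

*Atoms in $S$.* Let $l\in\mathcal O$, and let $t$ be an atom in $[l,l+1)\cap S$. Since $D(t)=0$, Lemma 2.5 and (2.10)–(2.11) give
$$c\,\nu([l,l+1))\le\Xi(t)/v(t)=\xi_t+o(1)\le CY_l.$$
By (2.10), these atoms contribute at most the sum in the statement.

*Atoms with $a<R+r$.* By (2.1),
$$\int\frac{\phi(x-s)\phi(x-a)}{f(x)}\,dx\le Ce^{sa+A|s+a|}\le e^{s(R+r)+Cs}.$$
By the mass bound in Lemma 2.3 and by (2.3), these atoms contribute at most
$$\exp\bigl(s(r+C)-\tfrac12(s-R)^2\bigr).$$
This tends to zero uniformly for $s\ge R+\bar r$, because $Rr=o(\bar r^2)$.

*Atoms with $a>\beta/2-r$.* Let $h$ be the part of $\hat f$ due to these atoms. For $x=\beta-w$ with $w\ge0$, we have
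$$\phi(x-a)\le\phi(\beta-a)\,e^{w(\beta/2+r)-w^2/2}.$$
Lemma 2.1 gives $h(\beta)\le L^C/n=L^C\sqrt{f(\beta)/n}$. Using (2.1), we find that
$$\sqrt n\,\frac{h(x)}{\sqrt{f(x)}}\le L^Ce^{(r+A)w-w^2/4}\le e^{Cr^2-w^2/8}.$$
Integration against $g_s$ bounds the contribution by $e^{Cr^2-c(\beta-2s)^2}=o(1)$. ∎

### 2.4 Counting zeros

We use the following consequence of Jensen's formula. If $\Phi$ is entire, $\Phi(0)\ne0$ and $0<\rho'<\rho$, then
$$\#\{\text{zeros of }\Phi\text{ in }|z|\le\rho'\}\le\frac{\log\bigl(\max_{|z|=\rho}|\Phi(z)|/|\Phi(0)|\bigr)}{\log(\rho/\rho')}.\tag{2.12}$$

**Proposition 2.7.** *Whp there is a point $t_+\in[R,R+3\bar r]$ such that*
$$\sqrt n\,|D(t_+)|\ge v(t_+)/2\qquad\text{and}\qquad N((t_+,\infty))\le CL+o(k).$$

*Proof.* We work on $\Omega$ and on the event of Lemma A.3. Call an integer $t\in\bar S$ *good* if $\xi_t<-1$. For good $t$, Lemma 2.5 and $\Xi(t)\ge0$ give $\sqrt nD(t)\le-v(t)/2$. Thus the entire function
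$$\Phi_t(z)=\sqrt n\,e^{-tz}D(t+z)/v(t)$$
satisfies $|\Phi_t(0)|\ge1/2$. By (2.3), $e^{-tx}v(t+x)\le v(t)e^{x^2/2+A|x|}$ for real $x$.

Let $t_1<\dots<t_p$ be the good points in $[R+2\bar r,\ \beta/2-2\bar r]$. By Lemma A.3, their spacings are $O(\log^2L)=o(\bar r)$. Also $t_1\le R+3\bar r$ and $t_p\ge\beta/2-3\bar r$. We take $t_+=t_1$ and consider three ranges.

*The range $[t_1,t_p]$.* Let $t=t_j$ and $\ell=t_{j+1}-t_j$. If $|z|\le2\ell$, then $\operatorname{Re}(t+z)\in\bar S$. Lemmas 2.5 and 2.6, together with (2.9) and (2.11), give
$$|\Phi_t(z)|\le e^{C\ell^2}\sum_lY_le^{-|l-t|}.$$
By (2.12) and $\log x\le x$,
$$N([t_j,t_{j+1}])\le C\ell^2+C\sum_lY_le^{-|l-t_j|}.$$
Summing over $j$ and applying Lemma A.3 yields $N([t_1,t_p])\le CL$.

*The range $[t_p,\beta/2+\bar r]$.* By (2.6), $|\Phi_{t_p}(z)|\le L^Ce^{C|z|^2}$. Applying (2.12) with radii $4\bar r$ and $8\bar r$ shows that this range contains $O(\bar r^2)=o(k)$ atoms.

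*The range $[\beta/2+\bar r,b]$.* Every atom is a zero of the entire function
$$\Psi(\theta)=D'(\theta)/\phi(b-\theta).$$
Put $\psi(x)=(x-\theta)\phi(x-\theta)$. Since $\int_{-\infty}^b\psi\,dx=-\phi(b-\theta)$, we have
$$D'(\theta)=\int_{(-\infty,b]}\psi\,d\sigma-\phi(b-\theta).$$
Suppose that $|\theta-2\beta|\le3\beta/2$, so that $s\ge\beta/2$. For $x=b-w$ with $w\ge0$, (2.1) and (b) give
$$\frac{|\phi(x-\theta)|}{|\phi(b-\theta)|}\sqrt{\frac{f(b)}{f(x)}}\le e^{w(b/2-s+A)-w^2/4}\le Ce^{-w^2/8}.$$
By (2.4) and $nf(b)\ge L^{-C}$, it follows that $|\Psi|\le L^C$ on this disc.

At the centre $\theta=2\beta$, all $n$ terms of $D'$ are negative. Keeping only the term of the largest observation, we get
$$|\Psi(2\beta)|\ge\frac{2\beta-b}{n\hat f(b)}\ge L^{-C}.$$
Apply (2.12) to $\Psi(2\beta+z)$ with radii $3\beta/2-\bar r$ and $3\beta/2$. The number of atoms in this range is at most $CL(\log L)/\bar r=o(L)$.

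There are no atoms beyond $b$, so the proof is complete. ∎

The next count uses the multiplicity of the zeros to obtain the exact leading constant.

**Proposition 2.8.** *For every $\varepsilon>0$ there is $\delta\in(0,1)$ such that whp the point $t_+$ of Proposition 2.7 satisfies*
$$N([-\delta R,t_+])\le(1+\varepsilon)k.$$

*Proof.* Write $t=t_+=(1+o(1))R$. Let $\rho=(1+\eta)R$, with $\eta>0$ fixed. The Poisson–Jensen formula gives
$$\sum_a\log\Bigl|\frac{\rho^2-\bar at}{\rho(t-a)}\Bigr|\le\log\max_{|\theta|=\rho}|D(\theta)|-\log|D(t)|.$$
The sum runs over the zeros of $D$ in $|a|<\rho$, with multiplicity, and all its terms are positive.

By (2.3), (2.6) and Proposition 2.7, the right side is at most
$$\tfrac12(\rho^2-t^2)+O(R)=2k\bigl(\eta+\tfrac12\eta^2+o(1)\bigr).$$
As a function of real $a\in(-\rho,t)$, the summand has derivative
$$\frac{\rho^2-t^2}{(\rho^2-at)(t-a)}>0.$$
Each zero in $[-\delta R,t]$ therefore contributes at least
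$$\log\frac{(1+\eta)^2+\delta}{(1+\eta)(1+\delta)}-o(1).$$
Every atom is counted at least twice, so
$$N([-\delta R,t])\le k\,\frac{\eta+\eta^2/2}{\log\frac{(1+\eta)^2+\delta}{(1+\eta)(1+\delta)}}+o(k).$$
The fraction tends to $1$ when first $\delta\to0$ and then $\eta\to0$. ∎

### 2.5 Concluding the proof of the upper bound

*Proof of Theorem 1.1: Upper bound.* Reflection of the sample leaves $k_n$ unchanged. Propositions 2.7 and 2.8 therefore also provide a point $t_-\le-R$ with the mirrored properties. By inclusion–exclusion and Lemma 2.4, whp
$$\begin{aligned}
N([t_-,t_+])&=N([t_-,\delta R])+N([-\delta R,t_+])-N([-\delta R,\delta R])\\
&\le2(1+\varepsilon)k-k_n+\varepsilon k\\
&=k_n+2\lceil L\rceil+3\varepsilon k.
\end{aligned}$$
At most $CL+o(k)$ atoms lie outside $[t_-,t_+]$. Since $k=k_n+\lceil L\rceil$, we obtain $K_n\le(1+4\varepsilon)k_n+CL$ whp, with $C$ independent of $\varepsilon\in(0,1)$. Replacing $\varepsilon$ by $\varepsilon/4$ gives the claim. ∎

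## 3 Proof of lower bound

The inequality $D\le0$ forces the estimator to cancel the positive excursions of the Gaussian process. By Lemma 2.6, each atom can do so only nearby.

*Proof of Theorem 1.1: Lower bound.* We work on $\Omega$ and on the event of Lemma A.3. For $t\in\bar S\cap\mathbb Z$, the inequality $D(t)\le0$ and Lemmas 2.5 and 2.6 give
$$(\xi_t)_+\le C\sum_{l\in\mathcal O}Y_le^{-|t-l|}+o(1).$$
Sum over $t$, and use Lemma A.3 and the Cauchy–Schwarz inequality:
$$cL\le C\sum_{l\in\mathcal O}Y_l+o(L)\le C\sqrt{|\mathcal O|\,L}+o(L).$$
Hence $N(S)\ge|\mathcal O|\ge c_0L$, where $c_0>0$ depends only on $A$.

The intervals $S$ and $[-R/2,R/2]$ are disjoint. Lemma 2.4 with $\delta=1/2$ thus gives
$$K_n\ge k_n-\varepsilon k+c_0L.$$
For $\varepsilon\le c_0/4$, the right side is at least $(1-\varepsilon)k_n+c_0L/2$. The statement for larger $\varepsilon$ follows from this. ∎

## A Auxiliary results

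For $|z|=\rho$ and $\operatorname{Re}z=s$ we have $|\phi(x-z)|=\phi(x)e^{xs-s^2+\rho^2/2}$. Maximising over $s\in[-\rho,\rho]$ gives
$$\max_{|z|\le\rho}|\phi(x-z)|\le\sqrt{\phi(x)}\,\exp\Bigl(\frac{\rho^2}2-\frac{(|x|-2\rho)_+^2}4\Bigr).\tag{A.1}$$
Let $\gamma_j$ be the minimum of $\int p^2\,dG$ over real monic polynomials $p$ of degree $j$. Multiplying a minimiser by the variable shows that $\gamma_{j+1}\le A^2\gamma_j$. Also $\gamma_0=1$.

**Lemma A.1.** *For every $j\ge1$ there is a probability measure $G_j$ on $[-A,A]$ with at most $j$ atoms such that*
$$H(f_{G_j},f)\le(C/j)^j\gamma_j.$$
*In particular, $k_n\le(1+o(1))\log n/(2\log\log n)$.*

*Proof.* If $G$ has at most $j$ atoms, take $G_j=G$. Otherwise let $G_j$ be the $j$-point Gauss quadrature of $G$. It is supported on the roots of the minimising polynomial and has the same moments as $G$ up to order $2j-1$. Hermite interpolation at these roots, each taken twice, gives
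$$|f(x)-f_{G_j}(x)|\le\frac{\gamma_j}{(2j)!}\max_{|a|\le A}|\phi^{(2j)}(x-a)|\le\gamma_j\,j^{-j}\max_{|z|\le\sqrt j+A}|\phi(x-z)|.$$
The last step is Cauchy's estimate. By (A.1) and (2.1),
$$H^2(f_{G_j},f)\le\int\frac{(f-f_{G_j})^2}{f}\le C^j\gamma_j^2j^{-2j}.$$
The bound on $k_n$ follows from $\gamma_j\le A^{2j}$. ∎

**Lemma A.2.** *Let $Q$ be a probability measure on $[-2L,2L]$ with $H(f_Q,f)\le L^3/\sqrt n$. Let $p$ be a monic polynomial of degree $j\le m$ whose roots all lie in $[-A,A]$. Then*
$$\Bigl|\int p\,d(Q-G)\Bigr|\le e^{CR}\sqrt{j!/n}.$$

*Proof.* First let $p(a)=a^j$. The Hermite polynomials, defined by $e^{xz-z^2/2}=\sum_j\mathrm{He}_j(x)z^j/j!$, satisfy $\int\mathrm{He}_j\,f_Q=\int a^j\,dQ$. Writing $d=|\sqrt{f_Q}-\sqrt f|$, we have
$$\Bigl|\int a^j\,d(Q-G)\Bigr|\le2\int|\mathrm{He}_j|\sqrt f\,d\;dx+\int|\mathrm{He}_j|\,d^2\,dx.$$
The addition formula and orthogonality give
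$$\int\mathrm{He}_j^2f\le\sum_l\binom jl^2A^{2l}(j-l)!\le j!\,e^{2A\sqrt j}.$$
By the Cauchy–Schwarz inequality, the first integral is at most $e^{CR}\sqrt{j!/n}$.

Cauchy's estimate on the circle of radius $\sqrt j$ gives $|\mathrm{He}_j(x)|\le\sqrt{j!}\,e^{R|x|+R^2}$. Since $R=o(L)$, the region $|x|\le4L$ contributes at most $\sqrt{j!}\,n^{-1+o(1)}$ to the second integral. For $|x|>4L$ we have $d^2\le2\phi(|x|-2L)$, and this region contributes at most $\sqrt{j!}/n$.

For general $p$, the coefficient of $a^{j-l}$ is at most $\binom jlA^l$ in modulus. It remains to note that
$$\sum_l\binom jlA^l\sqrt{(j-l)!}\le\sqrt{j!}\,e^{A\sqrt j}.\qquad∎$$

**Lemma A.3.** *Let $T=\bar S\cap\mathbb Z$, and call $t\in T$ good if $\xi_t<-1$. The following hold whp.*

1. *$\sum_{0\le l\le L}Y_l^2\le CL$.*
2. *$\sum_{t\in T}(\xi_t)_+\ge cL$.*
3. *Any $\lceil\log^2L\rceil$ consecutive points of $T$ include a good point. The squared distances between consecutive good points sum to at most $CL$.*

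*Proof.* The $\omega_j$ are i.i.d. with finite second moment, and
$$\sum_lY_l^2\le CL+C\sum_{|j|\le2L}\omega_j^2.$$
The law of large numbers gives the first claim.

By (2.10), the vector $(\xi_t)_{t\in T}$ has variances at least $c$ and a covariance matrix of operator norm at most $C$. Let $\varphi(x)$ be either $x_+$ or $(-1-x)_+$, and let $T'\subset T$. The sum $\sum_{t\in T'}\varphi(\xi_t)$ has mean at least $c|T'|$, and it is a $C\sqrt{|T'|}$-Lipschitz function of a standard Gaussian vector.

The Gaussian concentration inequality [2, Theorem 5.6] states that a $\Lambda$-Lipschitz function of a standard Gaussian vector falls below its mean by $x$ or more with probability at most $e^{-x^2/(2\Lambda^2)}$. It yields the second claim, and also
$$\mathbb P(T'\text{ contains no good point})\le e^{-c|T'|}.\tag{A.2}$$
A union bound now proves the first half of the third claim.

For each power of two $h\le\log^2L$, partition $\mathbb Z$ into blocks of $h$ consecutive integers. Let $M_h$ count the blocks contained in $T$ that have no good point. A gap of length $\ell\ge3$ between good points contains such a block, for the $h$ with $2h\le\ell-1<4h$. The sum of the squared gaps is therefore at most
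$$CL+16\sum_hh^2M_h.$$
Put $M=\lceil L/h^3\rceil$. By (A.2) and a union bound over sets of $M$ blocks,
$$\mathbb P(M_h\ge M)\le(Ch^2e^{-ch})^M\le2^{-M}$$
whenever $h$ exceeds a constant $h_0$. Thus whp $h^2M_h\le L/h$ for all $h>h_0$ under consideration. For $h\le h_0$ we have $h^2M_h\le h_0L$. Summing over powers of two proves the claim. ∎

**Lemma A.4.** *If $G$ is fixed and has a nonzero absolutely continuous part, then*
$$k_n\sim\frac{\log n}{2\log\log n}.$$

*Proof.* The upper bound is in Lemma A.1. For the lower bound, we let constants depend on $G$. There is a set $E\subset[-A,A]$ of positive Lebesgue measure on which $G$ dominates a positive multiple of Lebesgue measure. The integral $\int_E\log|a-z|\,da$ is bounded below uniformly in $z\in\mathbb C$. Factorising a monic polynomial and applying Jensen's inequality on $E$, we find that $\gamma_j\ge c^j$.

The polynomial $p_m$ of Section 2.2 is the square of a monic polynomial of degree $k$. The first bound in (2.7), which is deterministic, therefore gives
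$$c^k\le\gamma_k\le e^{CR}(2k)^k/\sqrt n.$$
Hence $k\log k+Ck\ge\frac12\log n$. Since $k_n=k-\lceil\sqrt{\log n}\rceil$, the claim follows. ∎

## References

[1] P. J. Bickel and H. Chernoff, Asymptotic distribution of the likelihood ratio statistic in a prototypical non regular problem, in *Statistics and Probability: A Raghu Raj Bahadur Festschrift*, Wiley Eastern, 1993, 83–96.

[2] S. Boucheron, G. Lugosi and P. Massart, *Concentration Inequalities*, Oxford University Press, 2013.

[3] A. Dytso, S. Yagli, H. V. Poor and S. Shamai, The capacity achieving distribution for the amplitude constrained additive Gaussian channel: an upper bound on the number of mass points, *IEEE Trans. Inform. Theory* 66 (2020), 2006–2022.

[4] J. A. Hartigan, A failure of likelihood asymptotics for normal mixtures, in *Proceedings of the Berkeley Conference in Honor of Jerzy Neyman and Jack Kiefer*, Vol. II, Wadsworth, 1985, 807–810.

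[5] W. Jiang and C.-H. Zhang, Rate of divergence of the nonparametric likelihood ratio test for Gaussian mixtures, *Bernoulli* 25 (2019), 3400–3420.

[6] S. Karlin and W. J. Studden, *Tchebycheff Systems*, Interscience, 1966.

[7] J. Kiefer and J. Wolfowitz, Consistency of the maximum likelihood estimator in the presence of infinitely many incidental parameters, *Ann. Math. Statist.* 27 (1956), 887–906.

[8] J. Komlós, P. Major and G. Tusnády, An approximation of partial sums of independent RV's, and the sample DF. I, *Z. Wahrsch. Verw. Gebiete* 32 (1975), 111–131.

[9] L. Leskelä and M. Zhukov, Sharp constants relating the sub-Gaussian norm and the sub-Gaussian parameter, arXiv preprint, July 2025.

[10] B. G. Lindsay, The geometry of mixture likelihoods: a general theory, *Ann. Statist.* 11 (1983), 86–94.

[11] B. G. Lindsay and K. Roeder, Uniqueness of estimation and identifiability in mixture models, *Canad. J. Statist.* 21 (1993), 139–147.

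[12] Y. Ma, Y. Wu and P. Yang, On the best approximation by finite Gaussian mixtures, arXiv:2404.08913.

[13] Y. Polyanskiy and Y. Wu, Self-regularizing property of nonparametric maximum likelihood estimator in mixture models, arXiv:2008.08244.

[14] S. Saha and A. Guntuboyina, On the nonparametric maximum likelihood estimator for Gaussian location mixture densities with application to Gaussian denoising, *Ann. Statist.* 48 (2020), 738–762.

[15] Y. Wu and P. Yang, Optimal estimation of Gaussian mixtures via denoised method of moments, *Ann. Statist.* 48 (2020), 1981–2007.

[16] C.-H. Zhang, Generalized maximum likelihood estimation of normal mixture densities, *Statist. Sinica* 19 (2009), 1297–1318.
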